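\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\KK}{\mathbb K}
\newcommand{\DD}{\mathbb D}
\newcommand{\calM}{\mathcal M}
\newcommand{\calF}{\mathcal F}
\newcommand{\calH}{\mathcal H}
\newcommand{\calP}{\mathcal P}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calK}{\mathcal K}
\newcommand{\calS}{\mathcal S}
\newcommand{\calW}{\mathcal W}
\newcommand{\calN}{\mathcal N}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\LG}{L^2_\diamond(\Gamma)}
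\DeclareMathOperator{\rank}{rank}

\title[One random current]{The planar Calder\'on problem\\ with one random current}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A planar conductivity in a $d$-dimensional analytic model class is known to be determined, almost surely, by $2d+1$ random scalar measurements, each made with its own current. We prove that one current is enough, with no regularity assumption on the conductivities and no analyticity of the model. The current may be applied, and the voltage read, on an arbitrarily small part of the boundary of any bounded Lipschitz domain. Moreover, $2d+1$ random linear functionals of that voltage suffice, while $2d$ in general do not. The main step is to show that the local Neumann-to-Dirichlet maps of two distinct bounded measurable conductivities differ by an operator of infinite rank. This strengthens the theorem of Astala and P\"aiv\"arinta and extends it to local data, by a proof that does not rely on it.
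\end{abstract}

\maketitle

\section{Introduction}

\subsection{Finite data and single experiments}
Uniqueness theorems for inverse boundary value problems assume that the response of a medium to every excitation is known. An actual experiment applies one excitation and returns finitely many numbers. Alberti, Poletti, Sanna and Santacesaria \cite{APSS} proved that an unknown in a $d$-dimensional analytic model class is identified almost surely by $2d+1$ random scalar measurements, provided that the full data identify it. In the Calder\'on problem \cite{Calderon}, each of these measurements uses a new current. This raises the following question \cite[Section~1.5]{APSS}:
\begin{center}
\emph{Does a single boundary current determine every conductivity in the class?}
\end{center}

The answer is known to be positive for $W^{2,\infty}$ conductivities in dimension at least three \cite{ASS}, and for piecewise polynomial conductivities on polyhedral partitions \cite{Harrach}. The plane is listed as an open case in \cite[Section~1.4]{ASS}. We settle it for all bounded measurable conductivities, with measurements on any open part of the boundary.

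\subsection{Main results at a glance}
Let $\Omega\subset\RR^2$ be a bounded connected Lipschitz domain, and let $\Gamma\subset\partial\Omega$ be nonempty and relatively open. The local Neumann-to-Dirichlet map $\Lambda_\sigma^\Gamma$ sends a current supported in $\Gamma$ to the voltage on $\Gamma$.

\smallskip
\paragraph{\emph{Infinite rank.}}
If $\sigma_1\neq\sigma_2$ are bounded, measurable and uniformly positive, then $\Lambda^\Gamma_{\sigma_1}-\Lambda^\Gamma_{\sigma_2}$ has infinite rank; see Theorem~\ref{thm:rank}. To our knowledge this is new already for $\Gamma=\partial\Omega$. For general $\Gamma$, even the weaker conclusion $\Lambda^\Gamma_{\sigma_1}\neq\Lambda^\Gamma_{\sigma_2}$ appears to be new at this regularity.

\smallskip
\paragraph{\emph{One current.}}
Let $\calM$ be a $d$-dimensional class of such conductivities, and let $f,g_1,\dots,g_{2d+1}$ be independent Gaussian functions on $\Gamma$. Almost surely, the numbers
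\[
 \bigl(\langle\Lambda_\sigma^\Gamma f,g_i\rangle_{L^2(\Gamma)}\bigr)_{i=1}^{2d+1}
\]
determine every $\sigma\in\calM$; see Theorem~\ref{thm:one}. No injectivity or rank hypothesis is left to check. The count $2d+1$ cannot be lowered, even if several currents are allowed; see Proposition~\ref{prop:sharp}.

\smallskip
\paragraph{\emph{Model classes without analyticity.}}
The dimension of a class is measured here by covering numbers of its data. Theorem~\ref{thm:abstract} shows that the main theorem of \cite{APSS}, in its Gaussian multilinear form, holds for all such classes. It also shows that one input can be shared by all the measurements when the ranks are large.

\subsection{Geometric mechanism}
A potential and its stream function form a solution $\phi$ of a Beltrami equation $\dbar\phi=\mu\overline{\partial\phi}$. We look for solutions $\phi=E\circ F$, where $E$ is an entire function without critical points and $F$ is a quasiregular map of bounded degree. If the difference of the two boundary maps has finite rank, Borsuk's theorem lets us choose $F$ so that $\phi$ has the same boundary data as a solution for the second conductivity. A continuity argument shows that this second solution also factors through $E$.

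We then take $E'(\zeta)=\exp((\zeta/\eps)^{2n})$ and let $n\to\infty$. Where $|F|>\eps$, the coefficient in the equation for $F$ oscillates and averages out, so that both factors become holomorphic and must coincide. This carries the data from $\Gamma$ to the boundary of a small neighbourhood of any chosen interior point. At a Lebesgue point, the problem is thereby reduced to the case of constant conductivities.

\subsection{Related works}
With full data, planar uniqueness is due to Nachman \cite{Nachman} for $W^{2,p}$ conductivities and to Astala and P\"aiv\"arinta \cite{AP} for bounded measurable ones. We take from \cite{AP} the reduction to a Beltrami equation and the idea of factoring its solutions. They use $E(\zeta)=e^{ik\zeta}$ with $F$ a homeomorphism, and show that $F$ tends to the identity as $k\to\infty$. Their scattering transform and $\dbar$-equation in $k$ are not used here. Entire functions with $E'=e^{\psi}$, for a polynomial $\psi$, are classical \cite{Nevanlinna}.

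For data on an arbitrary open part of the boundary, uniqueness was proved for sufficiently smooth coefficients by Imanuvilov, Uhlmann and Yamamoto \cite{IUY,IUY2}, and by Guillarmou and Tzou \cite{GT} on Riemann surfaces. For bounded measurable conductivities on simply connected domains, Astala, Lassas and P\"aiv\"arinta \cite{ALP} obtained uniqueness from the local Dirichlet-to-Neumann and Neumann-to-Dirichlet maps taken together. Reflection across the inaccessible boundary is used in \cite{ALP,GT}, and we use it too.

The closest works are \cite{ASS,Harrach}. Both deduce identifiability from one current from an infinite rank property, and we follow them in this; see \cite[Theorem~2.5]{ASS} and \cite[Lemma~1]{Harrach}. Infinite rank is obtained in \cite{ASS} from complex geometrical optics solutions, with full boundary data. In \cite{Harrach} it is obtained from monotonicity, which requires $\sigma_1-\sigma_2$ to have a sign on a set reachable from $\Gamma$. In the plane, the full-data problem linearized at a constant conductivity is closely related to Luecking's theorem on finite rank Toeplitz operators \cite{Luecking}.

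The count $2d+1$ for analytic responses is due to Sontag \cite{Sontag}. The covering argument behind Theorem~\ref{thm:abstract} is standard in the theory of random embeddings \cite{SYC,HK}, and was applied to rank-one measurements in \cite{RSB}. That theorem is a modest extension of these results. The main contribution of this paper is Theorem~\ref{thm:rank}.

\subsection{Open questions and comments}
We prove no stability estimate. Lipschitz stability from one current, as in \cite[Theorem~2.7]{ASS}, would follow from an infinite rank property for the linearized map. Our proof does not give this at a general bounded measurable conductivity.

The method is two-dimensional. Theorem~\ref{thm:rank} cannot hold as stated in dimension three, by the counterexample to uniqueness announced in \cite{OpenAI}. We do not address which regularity below $W^{2,\infty}$ is enough there. Nor do we treat the finite-dimensional analytic sampling of \cite[Section~2.2]{APSS}.

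\subsection{Organization of the paper}
Section~\ref{sec:abstract} contains the abstract framework and Theorem~\ref{thm:abstract}. The results on the Calder\'on problem are stated in Section~\ref{sec:calderon}. The abstract theorem is proved in Section~\ref{sec:proof-abstract}, the infinite rank theorem in Section~\ref{sec:proof-rank}, and the remaining results in Section~\ref{sec:proof-one}.

\section{Random multilinear measurements}\label{sec:abstract}

\subsection{Preliminaries}
Let $N(S,\delta)$ be the least number of balls of radius $\delta$ needed to cover a subset $S$ of a metric space. The upper box dimension of $S$ is
\[
 \dim_BS=\limsup_{\delta\to0}\frac{\log N(S,\delta)}{\log(1/\delta)}.
\]
We write $\calH^s$ for Hausdorff measure, so that $\calH^0$ is counting measure. If $s>\dim_BS$, then $\calH^s(S)=0$. In a Banach space, a set of finite box dimension has compact closure of the same dimension, and $\dim_B(S-S')\le\dim_BS+\dim_BS'$.

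\subsection{Gaussian multilinear sampling}
Let $H$ be a separable real Hilbert space. Let $\gamma$ be a nondegenerate Gaussian measure on $H$, so that every nonzero continuous linear functional has positive variance. For $r\ge1$ and $\KK\in\{\RR,\CC\}$, let $\mathcal L^r$ be the Banach space of bounded $\RR$-multilinear maps $H^r\to\KK$. The \emph{rank} of $T\in\mathcal L^r$ is the rank of the linear map $h\mapsto T(h,\cdot,\dots,\cdot)$.

The unknowns form a set $\calM$, and the forward map is $\calF\colon\calM\to\mathcal L^r$. A scalar measurement of $a\in\calM$ is a value $\calF(a)(z^1,\dots,z^r)$. This includes the setting of \cite[Section~2.3]{APSS}.

\subsection{Model classes}

\begin{definition}\label{def:class}
We call $\calM$ a \emph{model class} if $\calF(\calM)$ is a countable union of sets of finite upper box dimension. It has \emph{dimension at most $d$} if these sets can all be chosen of upper box dimension at most $d$.
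\end{definition}

\begin{example}\label{ex:param}
Suppose that $\calM$ is covered by countably many sets $\Psi_j(S_j)$, where $S_j\subset\RR^{d}$ and $\calF\circ\Psi_j$ is locally $\alpha$-H\"older. Then $\calM$ has dimension at most $d/\alpha$. A subanalytic set of dimension at most $d$ is a countable union of analytic submanifolds of dimension at most $d$. Hence the $d$-dimensional analytic model classes of \cite{APSS} have dimension at most $d$.
\end{example}

\subsection{Main abstract result}

\begin{theorem}\label{thm:abstract}
Let $\calM$ be a model class, and let $f$ and $z_i^l$ \textup($i\geq1$, $1\le l\le r$\textup) be independent samples with law $\gamma$. In \textup{(i)} and \textup{(ii)}, assume that $\calM$ has dimension at most $d$ and that $M>2d$ is an integer.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item If $\calF$ is injective, then almost surely $a\mapsto\bigl(\calF(a)(z_i^1,\dots,z_i^r)\bigr)_{i=1}^M$ is injective on $\calM$.
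\item If $r\ge2$ and $\rank(\calF(a_1)-\calF(a_2))\ge M$ whenever $a_1\ne a_2$, then almost surely $a\mapsto\bigl(\calF(a)(f,z_i^2,\dots,z_i^r)\bigr)_{i=1}^M$ is injective on $\calM$.
\item If $\calF(a_1)-\calF(a_2)$ has infinite rank whenever $a_1\ne a_2$, then almost surely $a\mapsto\calF(a)(f,\cdot,\dots,\cdot)$ is injective on $\calM$.
\end{enumerate}
\end{theorem}

\section{Application to the Calder\'on problem}\label{sec:calderon}

From now on, $\Omega\subset\RR^2$ is a bounded connected Lipschitz domain, not necessarily simply connected, and $\Gamma\subset\partial\Omega$ is nonempty and relatively open. Let $L^\infty_+(\Omega)$ be the set of real $L^\infty$ functions with positive essential infimum. Let $\LG$ be the space of real $L^2$ functions on $\Gamma$ with zero mean. For $\sigma\in L^\infty_+(\Omega)$ and $f\in\LG$, let $u_{\sigma,f}\in H^1(\Omega)$ be the function with zero mean on $\Gamma$ such that
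\[
 \int_\Omega\sigma\nabla u_{\sigma,f}\cdot\nabla w\,dx=\int_\Gamma fw\,ds,\qquad w\in H^1(\Omega).
\]
The local Neumann-to-Dirichlet map is
\[
 \Lambda^\Gamma_\sigma\colon\LG\to\LG,\qquad \Lambda_\sigma^\Gamma f=u_{\sigma,f}|_\Gamma .
\]

\subsection{Infinite rank}

\begin{theorem}\label{thm:rank}
Let $\sigma_1,\sigma_2\in L^\infty_+(\Omega)$. If $\Lambda^\Gamma_{\sigma_1}-\Lambda^\Gamma_{\sigma_2}$ has finite rank, then $\sigma_1=\sigma_2$ almost everywhere in $\Omega$. In particular, $\Lambda^\Gamma_\sigma$ determines $\sigma$.
\end{theorem}

\subsection{One random current}
We use the framework of Section~\ref{sec:abstract} with $H=\LG$, $r=2$ and $\calF(\sigma)(f,g)=\langle\Lambda^\Gamma_\sigma f,g\rangle_{L^2(\Gamma)}$.

\begin{theorem}\label{thm:one}
Let $\calM\subset L^\infty_+(\Omega)$ be a model class, and let $f,g_1,g_2,\dots$ be independent samples from a nondegenerate Gaussian measure on $\LG$.
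\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Almost surely, for all $\sigma_1,\sigma_2\in\calM$,
\[
 \Lambda^\Gamma_{\sigma_1}f=\Lambda^\Gamma_{\sigma_2}f\quad\Longrightarrow\quad\sigma_1=\sigma_2 .
\]
\item If $\calM$ has dimension at most $d$ and $M>2d$, then almost surely, for all $\sigma_1,\sigma_2\in\calM$,
\[
 \langle\Lambda^\Gamma_{\sigma_1}f,g_i\rangle=\langle\Lambda^\Gamma_{\sigma_2}f,g_i\rangle\ \text{ for }i=1,\dots,M\quad\Longrightarrow\quad\sigma_1=\sigma_2 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
The form associated with $\Lambda_\sigma^\Gamma$ is a restriction of the one associated with $\Lambda_\sigma^{\partial\Omega}$. By Example~\ref{ex:param}, part (ii) therefore applies with $M=2d+1$ to every planar analytic model class of dimension $d$ in \cite{APSS}. This covers analytic manifolds, sparse conductivities in an arbitrary $L^\infty$ dictionary, and moving triangulations.

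Under fixed ellipticity bounds, $\sigma\mapsto\Lambda^\Gamma_\sigma$ is H\"older continuous with respect to the $L^1(\Omega)$ norm \cite[Corollary~4.3 and Remark~4.4]{Rondi}; see also \cite[Lemma~4]{Harrach}. Hence part (i) applies to every subset of $L^\infty_+(\Omega)$ that is a countable union of sets of finite box dimension in $L^1(\Omega)$. This contains the planar piecewise polynomial class of \cite{Harrach}.
\end{remark}

\subsection{Optimality}

\begin{proposition}\label{prop:sharp}
For every integer $d\ge1$ there is a set $\calM\subset L^\infty_+(\Omega)$, the union of two disjoint $d$-dimensional affine discs, with the following property. For $M=2d$, the implication in Theorem~\ref{thm:one}\textup{(ii)} fails with positive probability. It also fails with positive probability if the $2d$ measurements use independent Gaussian currents.
\end{proposition}

\begin{remark}
Some restriction on $\calM$ is necessary in part (i). Given $f\ne0$, the harmonic function $u_{1,f}$ is the real part of a conformal coordinate near any of its noncritical points. Inserting a neutral coated disc \cite{HS} in that coordinate gives a conductivity $\sigma\ne1$ with $\Lambda_\sigma^\Gamma f=\Lambda_1^\Gamma f$.
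\end{remark}

\section{Proof of the abstract results}\label{sec:proof-abstract}

\begin{lemma}\label{lem:slice}
Let $k\ge1$ be an integer and $s\ge k$. Let $P$ be a metric space with $\calH^s(P)=0$, and let $p\mapsto T_p$ be a Lipschitz map into the bounded operators from $H$ to a real Banach space $Y$. Then, for $\gamma$-almost every $f$,
\[
 \calH^{s-k}\bigl(\{p\in P:\rank T_p\ge k,\ T_pf=0\}\bigr)=0 .
\]
\end{lemma}

\begin{proof}
If $\rank T_{p_0}\ge k$, choose a bounded linear map $\lambda\colon Y\to\RR^k$ such that $\lambda T_{p_0}$ is onto. The covariance of the Gaussian vector $\lambda T_pf$ is continuous in $p$ and invertible at $p_0$. So these vectors have uniformly bounded densities for $p$ in a neighbourhood $O$ of $p_0$. Since $P$ is separable, it suffices to treat one such $O$, and to consider only $\|f\|\le\rho$ for a fixed $\rho$.

For each $n$, cover $O$ by sets $B_{n,i}\subset O$ of diameter at most $\delta_{n,i}>0$, with $\sum_i\delta_{n,i}^s\le2^{-n}$. Pick $p_{n,i}\in B_{n,i}$. If $\|f\|\le\rho$ and $T_pf=0$ for some $p\in B_{n,i}$, then $f$ lies in
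\[
 A_{n,i}=\{f:|\lambda T_{p_{n,i}}f|\le C\rho\,\delta_{n,i}\},\qquad\text{and}\qquad\gamma(A_{n,i})\le C'\delta_{n,i}^k .
\]
Thus $\sum_{n,i}\delta_{n,i}^{s-k}\mathbf 1_{A_{n,i}}$ has finite expectation. Almost surely, $\sum_i\delta_{n,i}^{s-k}\mathbf 1_{A_{n,i}}(f)\to0$ as $n\to\infty$. The sets $B_{n,i}$ with $f\in A_{n,i}$ cover $\{p\in O:T_pf=0\}$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abstract}]
In (i) and (ii), the differences $\calF(a_1)-\calF(a_2)$ with $a_1\neq a_2$ lie in a $\sigma$-compact set $\calD$ with $\calH^M(\calD)=0$. Lower bounds on the rank are open conditions. So we may assume that all elements of $\calD$ are nonzero in (i), and have rank at least $M$ in (ii). The event that some $T\in\calD$ is annihilated by all the measurements is a countable union of closed sets. By Fubini's theorem, we may therefore choose the samples one after another.

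(i) Let $P\subset\mathcal L^r\setminus\{0\}$ satisfy $\calH^s(P)=0$, with $s\ge1$. If $T\in P$ and $T(z^1,\dots,z^r)=0$, let $l$ be the first index such that $T(z^1,\dots,z^l,\cdot)=0$. The operator $h\mapsto T(z^1,\dots,z^{l-1},h,\cdot)$ is nonzero, is Lipschitz in $T$, and annihilates $z^l$. Apply Lemma~\ref{lem:slice} with $k=1$ for each $l$. It shows that $\{T\in P:T(z^1,\dots,z^r)=0\}$ is $\calH^{s-1}$-null for almost every successive choice of $z^1,\dots,z^r$. After $M$ such steps, starting from $\calD$, the remaining set is $\calH^0$-null, hence empty.

(ii) By Lemma~\ref{lem:slice} with $s=k=M$, almost surely $T(f,\cdot)\ne0$ for all $T\in\calD$. These $(r-1)$-linear forms make up a Lipschitz image of $\calD$, which is $\calH^M$-null. The argument of (i) applies to it.

(iii) The differences lie in countably many sets of finite box dimension. Apply Lemma~\ref{lem:slice} to each of them, with $s=k$ larger than its dimension.
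\end{proof}

\section{Proof of the infinite rank theorem}\label{sec:proof-rank}

Throughout this section, $\Lambda^\Gamma_{\sigma_1}-\Lambda^\Gamma_{\sigma_2}$ has finite rank. We set $\mu_j=(1-\sigma_j)/(1+\sigma_j)$ and fix $\kappa\in(0,1)$ with $|\mu_j|\le\kappa$. The open disc of centre $z$ and radius $\rho$ is $D(z,\rho)$, and $\DD=D(0,1)$.

\subsection{Preliminaries}
We call a complex function $F\in H^1_{\rm loc}$ on a domain in a Riemann surface \emph{quasiregular} if $|\dbar F|\le\kappa|\partial F|$ almost everywhere. The following facts can be found in \cite[Chapters~3--5]{AIM}.

\begin{enumerate}[label=\textup{(Q\arabic*)},leftmargin=*]
\item A quasiregular function on a planar domain has the form $h\circ\varphi$, where $h$ is holomorphic and $\varphi$ is a quasiregular homeomorphism of $\CC$ fixing $0$ and $1$. These homeomorphisms form a compact family under locally uniform convergence. In particular, a nonconstant quasiregular function is continuous, open and discrete, has positive local degree, and obeys the maximum principle.
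\item A locally bounded sequence of quasiregular functions is bounded in $H^1_{\rm loc}$. It has a subsequence converging locally uniformly to a quasiregular function.
\item There are $p>2$ and $C>0$, depending only on $\kappa$, such that $\|\nabla w\|_{L^p}\le C\|\dbar w-\nu\overline{\partial w}\|_{L^p}$ whenever $w\in H^1(\CC)$ has compact support, $|\nu|\le\kappa$, and the right-hand side is finite.
\end{enumerate}

We also use Borsuk's theorem for the Leray--Schauder degree \cite[Section~8]{Deimling}, in the following form.
\begin{enumerate}[label=\textup{(B)},leftmargin=*]
\item Let $O$ be a bounded, open, symmetric neighbourhood of $0$ in a real Banach space $Z$. Let $\Xi\colon\overline O\to Z$ be continuous and odd, with $(I-\Xi)(\overline O)$ relatively compact. If $\Xi$ takes values in a proper closed subspace, then it has a zero on $\partial O$.
\end{enumerate}
Indeed, otherwise the degree of $\Xi$ would be odd, and its range would contain a ball about $0$.

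\begin{lemma}\label{lem:valence}
Let $\Phi_n$ be quasiregular on $D(0,R_n)$, with $R_n\to\infty$. Assume that $\Phi_n$ takes each value at most $N$ times, that $\Phi_n(0)=0$, and that $\max_{\overline\DD}|\Phi_n|=1$. Then a subsequence converges locally uniformly on $\CC$ to a quasiregular function $\Phi$ with $|\Phi(z)|\to\infty$ as $z\to\infty$.
\end{lemma}

\begin{proof}
Write $\Phi_n=h_n\circ\varphi_n$ as in (Q1), and assume that $\varphi_n\to\varphi$. The domains of the $h_n$ exhaust $\CC$, and $|h_n|\le1$ on a fixed disc. Along a subsequence, the at most $2N$ points where $h_n\in\{0,1\}$ converge in the Riemann sphere. By Montel's theorem, $(h_n)$ is normal outside a finite set, and no subsequence tends to $\infty$. By the maximum principle it is locally bounded in $\CC$, so we may assume that $h_n\to h$ with $h$ entire.

The limit $\Phi=h\circ\varphi$ is nonconstant by the normalization. By Hurwitz's theorem, $h$ takes each value at most $N$ times. Hence $h$ is a nonconstant polynomial.
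\end{proof}

\subsection{Doubling the domain}
Shrinking $\Gamma$ restricts the form $\langle(\Lambda^\Gamma_{\sigma_1}-\Lambda^\Gamma_{\sigma_2})f,g\rangle$ to a subspace. So we may assume that $\Gamma$ is an open arc with two distinct endpoints.

The boundary of $\Omega$ consists of finitely many disjoint Jordan curves. Repeated use of the theorems of Riemann and Carath\'eodory gives a conformal map $\chi$ from $\Omega$ onto
\[
 \Omega'=\{z\in\DD:\operatorname{Im}z>0\}\setminus\mathcal O
\]
that extends to a homeomorphism of the closures and sends $\Gamma$ onto the open upper unit semicircle. Here $\mathcal O$ is a finite, possibly empty, union of disjoint closed Jordan regions with analytic boundaries, contained in the open half-disc.

Let $X$ be the Schottky double of $\{\operatorname{Im}z>0\}\setminus\mathcal O$, viewed as a domain in the Riemann sphere. It is a compact Riemann surface with an antiholomorphic involution $\iota$ that exchanges the two copies of this domain. If $\mathcal O=\varnothing$, then $X$ is the sphere and $\iota(z)=\bar z$. In all cases $X$ contains the disc $X_\infty=\{1<|z|\le\infty\}$, and $\iota$ fixes $\infty$. Set
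\[
 K=X\setminus X_\infty,\qquad X^*=X\setminus\{\infty\}.
\]
Up to a null set, $K=\Omega'\cup\iota(\Omega')$. We fix a smooth metric on $X$ to define norms. Let $\calA$ be the finite-dimensional space of antiholomorphic $1$-forms on $X$. We use the Hodge decomposition and the Riemann--Roch theorem on $X$; see \cite{Forster}.

Transport $\sigma_j$ and $\mu_j$ to $\Omega'$ by $\chi$, extend them evenly under $\iota$, and put $\sigma_j=1$, $\mu_j=0$ on $X_\infty$. A function $\phi$ is \emph{symmetric} if $\phi\circ\iota=\overline\phi$. Let $\calS_j$ be the real vector space of symmetric solutions $\phi\in H^1_{\rm loc}(X^*)$ of
\begin{equation}\label{eq:beltrami}
 \dbar\phi=\mu_j\,\overline{\partial\phi}.
\end{equation}
This is an identity between $(0,1)$-forms, so it does not depend on the coordinate. For $\phi=u+iv$ it is equivalent to $dv=\sigma_j*du$, where $*$ is the Hodge star.

\begin{lemma}\label{lem:transfer}
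There are $R\in\mathbb N$, a bounded $\RR$-linear map $L\colon H^1(\Omega';\CC)\to\RR^R$, and a linear map $T\colon\{\phi\in\calS_1:L\phi=0\}\to\calS_2$ such that
\begin{equation}\label{eq:transfer}
 T\phi=\phi\ \text{ on }X_\infty\setminus\{\infty\},\qquad \max_K|T\phi|\le\max_K|\phi| .
\end{equation}
\end{lemma}

\begin{proof}
Let $w\in H^1(\Omega)$ have zero trace on $\Gamma$. Let $\widetilde w$ be the $\iota$-even function equal to $w\circ\chi^{-1}$ on $\Omega'$ and to $0$ on $X_\infty$. We claim that $\widetilde w\in H^1(X)$. If $w$ is bounded and vanishes near $\overline\Gamma$, this follows from the conformal invariance of the Dirichlet integral and from even reflection. A general $w$ is an $H^1$ limit of such functions: truncate it, cut it off logarithmically near the two endpoints of $\Gamma$, and approximate its part near $\Gamma$ in $H^1_0(\Omega)$. The claim follows, again by conformal invariance.

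Let $\calW=H^1(\Omega;\RR)/\RR$, let $\calW_0$ be the subspace of classes with constant trace on $\Gamma$, and let $\calN\subset\calW^*$ be its annihilator. The functionals $w\mapsto\int_\Gamma fw$, with $f\in\LG$, have common kernel $\calW_0$. Hence they are dense in $\calN$. Define isomorphisms $A_j\colon\calW\to\calW^*$ by $(A_jU)(w)=\int_\Omega\sigma_j\nabla U\cdot\nabla w$. The bounded operator
\[
 \calN\to\calW/\calW_0,\qquad \ell\mapsto A_2^{-1}\ell-A_1^{-1}\ell,
\]
has finite rank on that dense subspace, by hypothesis. So it has finite rank.

Let $V=A_1^{-1}\calN$. For $U$ in a closed subspace of finite codimension in $V$, the class $A_2^{-1}A_1U-U$ thus has a unique representative $w$ with zero trace on $\Gamma$. Consider the form $\sigma_2*d(U+w)-\sigma_1*dU$. Transport it to $\Omega'$, extend it oddly under $\iota$, and extend it by zero to $X_\infty$. Call the resulting $L^2$ form $\alpha$. It is weakly closed on $X$, because $A_2(U+w)=A_1U$ on each half of $K$.

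The form $\alpha$ depends linearly and boundedly on $U$, and it is exact if it is orthogonal to the harmonic forms. So $\alpha=dv'$, with $v'\in H^1(X)$, for all $U$ in a closed subspace $V'$ of finite codimension in $V$. We normalize $v'=0$ on $X_\infty$, and then $v'$ is odd. Choose a bounded linear map $L_0\colon\calW\to\RR^R$ with $V\cap\ker L_0=V'$, and put $L\phi=L_0(\operatorname{Re}\phi\circ\chi)$.

Now let $\phi=u+iv\in\calS_1$ and $U=u\circ\chi$. For every $w$ with zero trace on $\Gamma$, the function $\widetilde w$ has compact support in $X^*$. Since $\sigma_1*du$ is exact,
\[
 2(A_1U)(w)=\int_Xd\widetilde w\wedge\sigma_1*du=0 .
\]
Thus $U\in V$. If $L\phi=0$, then $U\in V'$, and we set $T\phi=\phi+\widetilde w+iv'$ with $w,v'$ as above. This function is symmetric, equals $\phi$ outside $K$, and satisfies $d(v+v')=\sigma_2*d(u+\widetilde w)$. So it belongs to $\calS_2$. The inequality in \eqref{eq:transfer} is the maximum principle on $K$.
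\end{proof}

\subsection{A linear Beltrami problem}
By the Riemann--Roch theorem, there is a nonconstant meromorphic function $q_0$ on $X$ whose only pole is $\infty$. Put $q_0^*=\overline{q_0\circ\iota}$. The functions $q_0+q_0^*$ and $i(q_0-q_0^*)$ are symmetric, and one of them is nonconstant; call it $q$. Let
\begin{equation}\label{eq:P}
 \calP=\operatorname{span}_\RR\{q,q^2,\dots,q^m\},\qquad m=\dim_\RR\calA+R+3,
\end{equation}
with a fixed norm $|\cdot|$. Every nonzero $Q\in\calP$ has a pole at $\infty$, of order at most $N$, where $N$ is the order of the pole of $q^m$.

\begin{lemma}\label{lem:linear}
Let $Q\in\calP$, and let $\nu\in L^\infty(X;\CC)$ satisfy $|\nu|\le\kappa$ and $\nu=0$ on $X_\infty$. There is a unique pair $(w,\eta)\in(H^1\cap C)(X)\times\calA$ such that $w(\infty)=0$ and $G=Q+w$ solves
\begin{equation}\label{eq:linear}
 \dbar G=\nu\,\overline{\partial G}+\eta\quad\text{in }X^*.
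\end{equation}
The pair is $\RR$-linear in $Q$, and $w$ is symmetric if $\nu$ is. There are $\beta\in(0,1)$ and $C_0$, independent of $\nu$ and $Q$, such that
\begin{equation}\label{eq:bound}
 \|w\|_{H^1(X)}+\|w\|_{C^{0,\beta}(X)}+\|\eta\|\le C_0|Q| .
\end{equation}
If $\nu_n\to\nu$ almost everywhere and $Q_n\to Q$, then $w_n\to w$ in $H^1$ and uniformly, and $\eta_n\to\eta$.
\end{lemma}

\begin{proof}
The square integrable $(0,1)$-forms split orthogonally as $\dbar H^1(X)\oplus\calA$. Let $\Pi$ be the projection onto the first summand. Then \eqref{eq:linear} is equivalent to
\[
 \dbar w=\Pi\bigl(\nu\,\overline{\partial Q+\partial w}\bigr),\qquad \eta=(\Pi-I)\bigl(\nu\,\overline{\partial G}\bigr).
\]
The form $\nu\overline{\partial Q}$ is bounded, because $\nu$ vanishes near $\infty$. By Stokes' theorem, $\|\partial w\|_{L^2}=\|\dbar w\|_{L^2}$. So the first equation is a fixed point problem for a $\kappa$-contraction on $H^1(X)/\CC$. This gives existence, uniqueness modulo constants, linearity, and the bound $\|dw\|_{L^2}+\|\eta\|\le C|Q|$.

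The right-hand side of $\dbar w-\nu\overline{\partial w}=\nu\overline{\partial Q}+\eta$ is bounded pointwise by $C|Q|$. Take the representative $w$ of zero mean, multiply it by cutoff functions in charts, and apply (Q3) and the Sobolev inequality. This yields $\|w\|_{W^{1,p}(X)}\le C|Q|$. Hence $w$ is H\"older continuous, we can normalize $w(\infty)=0$, and \eqref{eq:bound} follows.

If $\nu$ is symmetric, then $\overline{w\circ\iota}$ solves the same problem, with $\overline{\iota^*\eta}$ in place of $\eta$. So it equals $w$. Finally, subtracting the equations gives
\[
 (1-\kappa)\|\dbar(w_n-w)\|_{L^2}\le\|(\nu_n-\nu)\partial G\|_{L^2(K)}+C|Q_n-Q|\longrightarrow0 .
\]
Together with \eqref{eq:bound} and the Arzel\`a--Ascoli theorem, this proves the last assertion.
\end{proof}

Let $\calK$ be the set of functions $F=Q+w$ that are quasiregular on $X^*$ and holomorphic on $X_\infty\setminus\{\infty\}$, where $Q\in\calP$, $|Q|=1$, and $\|w\|_{H^1}+\|w\|_{C^{0,\beta}}\le C_0$. Every sequence in $\calK$ has a subsequence along which $Q$ converges, and $w$ converges uniformly and weakly in $H^1$. The limit lies in $\calK$ by (Q2). Each $F\in\calK$ maps $X$ to the Riemann sphere with a single pole, of order between $1$ and $N$. Since its local degrees are positive, it takes each value at most $N$ times.

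\subsection{Lifting through an entire function}
The family $\calK$ does not depend on the polynomial $\psi$ in the next statement. This uniformity will allow us to pass to the limit.

\begin{proposition}\label{prop:lift}
Let $z_0\in\Omega'$, let $\psi$ be an even polynomial with real coefficients, and let $\theta=e^{\overline\psi-\psi}$. There are $F_1,F_2\in\calK$ such that $F_1(z_0)=0$, $F_1=F_2$ on $X_\infty$, and
\begin{equation}\label{eq:nonlinear}
 \dbar F_j=\mu_j\,\theta(F_j)\,\overline{\partial F_j}\quad\text{in }X^*,\qquad j=1,2.
\end{equation}
\end{proposition}

\begin{proof}
For $t\in[0,1]$ put
\[
 E_t(\zeta)=\int_0^\zeta e^{t\psi(s)}\,ds,\qquad \theta_t=\overline{E_t'}/E_t'=e^{t(\overline\psi-\psi)} .
\]
The entire function $E_t$ is odd and has no critical points, and $E_0$ is the identity. The function $\theta_t$ is even and has modulus one. Both commute with complex conjugation. By the chain rule, for continuous $F\in H^1_{\rm loc}$,
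\begin{equation}\label{eq:chain}
 E_t\circ F\text{ solves \eqref{eq:beltrami}}\quad\Longleftrightarrow\quad \dbar F=\mu_j\,\theta_t(F)\,\overline{\partial F}.
\end{equation}

\smallskip
\noindent\emph{Step 1: the solution set.}
Let $\mathcal C$ be the real Banach space of continuous symmetric functions on $K$. For $\xi=(F,t,Q)\in\mathcal C\times[0,1]\times\calP$, let $G_\xi$ and $\eta_\xi$ be given by Lemma~\ref{lem:linear} with $\nu=\mu_1\theta_t(F)$, which is symmetric. Define
\[
 B_\xi=\bigl(\eta_\xi,\ G_\xi(z_0),\ L(E_t\circ G_\xi)\bigr)\in\calA\times\CC\times\RR^R .
\]
By Lemma~\ref{lem:linear}, both $G_\xi|_K\in\mathcal C$ and $B_\xi$ are continuous in $\xi$. For $|Q|\le1$, the first ranges in a relatively compact set and the second in a bounded set. Both change sign under $\xi\mapsto\xi^-=(-F,t,-Q)$. Hence
\[
 \Sigma=\{\xi=(F,t,Q):|Q|=1,\ F=G_\xi|_K,\ B_\xi=0\}
\]
is closed and invariant under $\xi\mapsto\xi^-$.

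For $\xi\in\Sigma$, the function $F_1=G_\xi$ lies in $\calK$ and vanishes at $z_0$. By \eqref{eq:chain}, $\phi_1=E_t\circ F_1$ belongs to $\calS_1$, and $L\phi_1=0$. So $\phi_2=T\phi_1\in\calS_2$ is defined. By \eqref{eq:transfer} and the linearity of $T$, the restriction $\phi_2|_K$ depends continuously on $\xi\in\Sigma$ in the uniform norm.

\smallskip
\noindent\emph{Step 2: lifts.}
Let $\Sigma_+$ be the set of $\xi\in\Sigma$ for which there is a continuous $F_2\colon X^*\to\CC$ with
\begin{equation}\label{eq:lift}
 E_t\circ F_2=\phi_2\ \text{ on }X^*,\qquad F_2=F_1\ \text{ on }X_\infty\setminus\{\infty\}.
\end{equation}
This set is invariant under $\xi\mapsto\xi^-$, and it contains every point of $\Sigma$ with $t=0$.

A lift $F_2$ is locally a holomorphic function of $\phi_2$. So it lies in $H^1_{\rm loc}$, and by \eqref{eq:chain} it solves $\dbar F_2=\mu_2\theta_t(F_2)\overline{\partial F_2}$. Since $F_2=F_1$ near $\infty$, it is the solution in Lemma~\ref{lem:linear} for the same $Q$ and for $\nu=\mu_2\theta_t(F_2)$, with $\eta=0$. By \eqref{eq:bound}, $F_2\in\calK$. It therefore remains to find a point of $\Sigma_+$ with $t=1$.

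The set $\Sigma_+$ is closed. Indeed, if $\xi_n\in\Sigma_+$ and $\xi_n\to\xi$, then a subsequence of the lifts converges in $\calK$, and \eqref{eq:lift} passes to the limit.

It is also open in $\Sigma$. Let $\xi\in\Sigma_+$ have lift $F_2$. The set $F_2(K)$ is compact and $E_t'$ has no zeros. So there are $\delta,\delta'>0$ such that, for all $\tilde t$ near $t$ and all $x\in K$, the function $E_{\tilde t}$ is injective on $D(F_2(x),\delta)$ and its image there contains $D(\phi_2(x),\delta')$. For $\tilde\xi\in\Sigma$ near $\xi$ and $x\in K$, let $\tilde F_2(x)$ be the unique solution $\zeta\in D(F_2(x),\delta)$ of $E_{\tilde t}(\zeta)=\tilde\phi_2(x)$. This defines a continuous function on $K$. On $\partial K$ we have $F_2=F_1$ and $\tilde\phi_2=\tilde\phi_1$, and $\tilde F_1$ is uniformly close to $F_1$. Uniqueness gives $\tilde F_2=\tilde F_1$ on $\partial K$. Extending $\tilde F_2$ by $\tilde F_1$ outside $K$ produces a lift for $\tilde\xi$.

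\smallskip
\noindent\emph{Step 3: Borsuk's theorem.}
The sets $\Sigma_+$ and $\Sigma\setminus\Sigma_+$ are closed, disjoint and invariant. So there is a continuous function $\tau\colon\mathcal C\times[0,1]\times\calP\to[0,1]$ with
\[
 \tau(\xi^-)=\tau(\xi),\qquad \tau=1\text{ on }\Sigma_+,\qquad \tau=0\text{ on }\Sigma\setminus\Sigma_+ .
\]
By \eqref{eq:P}, there is an injective $\RR$-linear map $J$ from $\calA\times\CC\times\RR^R$ onto a proper subspace of $\calP$. Let $C_1$ bound $\max_K|G_\xi|$ for $|Q|\le1$. In $Z=\mathcal C\times\calP\times\calP$, consider
\[
 O=\{(F,y,Q):\|F\|<C_1+1,\ |y|<2,\ |Q|<1\}
\]
and the map
\[
 \Xi(F,y,Q)=\bigl(F-G_\xi|_K,\ y-\tau(\xi)Q,\ JB_\xi\bigr),\qquad \xi=(F,\min\{|y|,1\},Q).
\]
This map satisfies the hypotheses of (B), so it has a zero on $\partial O$. At this zero $\|F\|\le C_1$ and $|y|\le1$, which forces $|Q|=1$. Hence $\xi\in\Sigma$, and its parameter is $t=|y|=\tau(\xi)$. If $\xi\notin\Sigma_+$, then $t=0$, which is impossible by Step 2. So $\xi\in\Sigma_+$ and $t=1$.
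\end{proof}

\subsection{Localization}

\begin{proposition}\label{prop:local}
For every $z_0\in\Omega'$ and $\eps>0$ there are $F_1,F_2\in\calK$ with $F_1(z_0)=0$ such that
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item the sets $\{|F_1|<\eps\}$ and $\{|F_2|<\eps\}$ coincide; call this set $W$;
\item $F_1=F_2$ on $X\setminus W$;
\item $\dbar F_j=\mu_j\overline{\partial F_j}$ in $W$, for $j=1,2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{prop:lift} with $\psi_n(\zeta)=(\zeta/\eps)^{2n}$ and $\theta^{(n)}=e^{\overline{\psi_n}-\psi_n}$. We obtain $F_{1,n},F_{2,n}\in\calK$. Along a subsequence they converge to $F_1,F_2\in\calK$, with $F_1(z_0)=0$ and $F_1=F_2$ on $X_\infty$.

On compact subsets of $\{|F_j|<\eps\}$ we have $\theta^{(n)}(F_{j,n})\to1$ uniformly. Taking weak limits in \eqref{eq:nonlinear} gives $\dbar F_j=\mu_j\overline{\partial F_j}$ on this set.

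\smallskip
\noindent\emph{The limit $F_j$ is holomorphic where $|F_j|>\eps$.}
We use an explicit corrector, as in homogenization theory. Let $D$ be a coordinate disc whose closure lies in $\{\eps<|F_j|<\infty\}$. For large $n$, the sets $F_{j,n}(D)$ lie in a fixed compact annulus contained in $\{|\zeta|>\eps\}$. On this annulus, $|\psi_n'|\to\infty$ and $|\psi_n''|/|\psi_n'|^2\to0$ uniformly. For $b\in[-\kappa,\kappa]$ define
\[
 \omega_n=\theta^{(n)}\,\frac{\psi_n'}{\overline{\psi_n'}},\qquad
 c_n(b,\zeta)=\frac{\log\bigl(1-b\,\omega_n(\zeta)\bigr)}{\psi_n'(\zeta)},
\]
with the principal logarithm; note that $|\omega_n|=1$. We have
\[
 \partial_\zeta\omega_n=-\omega_n\Bigl(\psi_n'-\frac{\psi_n''}{\psi_n'}\Bigr),\qquad
 \partial_{\bar\zeta}\omega_n=\omega_n\overline{\Bigl(\psi_n'-\frac{\psi_n''}{\psi_n'}\Bigr)} .
\]
Hence, uniformly in $b$ and $\zeta$, we have $c_n\to0$, $\partial_bc_n\to0$ and
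\[
 1+\partial_\zeta c_n=\frac1{1-b\,\omega_n}+o(1),\qquad
 \partial_{\bar\zeta}c_n=-\frac{b\,\theta^{(n)}}{1-b\,\omega_n}+o(1).
\]

Now let $b\colon\overline D\to[-\kappa,\kappa]$ be smooth, and put $H_n=F_{j,n}+c_n(b,F_{j,n})$. Then $H_n\to F_j$ uniformly on $D$. By the chain rule and \eqref{eq:nonlinear},
\[
 \dbar H_n=\frac{(\mu_j-b)\,\theta^{(n)}(F_{j,n})}{1-b\,\omega_n(F_{j,n})}\,\overline{\partial F_{j,n}}+o(1)\bigl(1+|\nabla F_{j,n}|\bigr).
\]
The gradients $\nabla F_{j,n}$ are bounded in $L^2(D)$, so
\[
 \|\dbar F_j\|_{L^1(D)}\le\liminf_{n\to\infty}\|\dbar H_n\|_{L^1(D)}\le C\|\mu_j-b\|_{L^2(D)},
\]
with $C$ independent of $b$. Letting $b\to\mu_j$ in $L^2(D)$ gives $\dbar F_j=0$ in $D$.

\smallskip
\noindent\emph{Unique continuation.}
Let $U_j=\{x\in X:|F_j(x)|>\eps\}$. This open set contains $\infty$, and $F_j$ is meromorphic on it. It is connected, since a component not containing $\infty$ would violate the maximum principle. Let $U$ be the component of $U_1\cap U_2$ that contains $\infty$. By the identity theorem, $F_1=F_2$ on $U$, and hence on $\overline U$.

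At a point of $\partial U$, one of $|F_1|$, $|F_2|$ equals $\eps$, and therefore both do. So $U$ is open and closed in each $U_j$, which gives $U=U_1=U_2$. Since $F_j$ is an open map, $\overline U=\{|F_j|\ge\eps\}$ for $j=1,2$. This proves (i) and (ii).
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Let $z_0\in\Omega'$ be a Lebesgue point of both $\mu_1$ and $\mu_2$, and put $b_j=\mu_j(z_0)$. It suffices to show that $b_1=b_2$.

Take $\eps_n\to0$, and let $F_{1,n},F_{2,n},W_n$ be given by Proposition~\ref{prop:local} with $\eps=\eps_n$. Let $\rho_n>0$ be the largest radius such that $D(z_0,\rho_n)\subset W_n\cap\Omega'$. Then $\rho_n\to0$. Otherwise a subsequence of $F_{1,n}$ would converge to an element of $\calK$ that vanishes on a disc, although such elements take each value at most $N$ times. Define
\[
 \Phi_{j,n}(z)=\eps_n^{-1}F_{j,n}(z_0+\rho_nz)
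\]
on discs whose radii tend to infinity. For large $n$, the functions $\Phi_{1,n}$ satisfy the hypotheses of Lemma~\ref{lem:valence}. Moreover $|\Phi_{2,n}|\le\max\{1,|\Phi_{1,n}|\}$, by (i) and (ii) of Proposition~\ref{prop:local}. By (Q2), along a subsequence $\Phi_{j,n}\to\Phi_j$ locally uniformly and weakly in $H^1_{\rm loc}(\CC)$, for $j=1,2$. The set
\[
 W=\{|\Phi_1|<1\}
\]
is open, bounded and contains $0$.

By (ii), $\Phi_1=\Phi_2$ on $\{|\Phi_1|>1\}$. Since $\Phi_1$ is an open map, the closure of this set contains $\partial W$. Hence $\Phi_1=\Phi_2$ on $\partial W$.

Since $z_0$ is a Lebesgue point, $\mu_j(z_0+\rho_n\,\cdot)\to b_j$ in $L^2_{\rm loc}(\CC)$. Passing to the limit in (iii) on compact subsets of $W$ gives
\[
 \dbar\Phi_j=b_j\,\overline{\partial\Phi_j}\quad\text{in }W .
\]
Thus $\Phi_j-b_j\overline{\Phi_j}$ is holomorphic in $W$. As $|b_j|<1$, it follows that $\Phi_j$ is harmonic there. By the maximum principle, $\Phi_1=\Phi_2$ in $W$. Subtracting the two equations gives $(b_1-b_2)\overline{\partial\Phi_1}=0$ in $W$. If $b_1\ne b_2$, then $\partial\Phi_1=\dbar\Phi_1=0$ in $W$, which is impossible for an open map. Hence $b_1=b_2$.
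\end{proof}

\section{Proofs of the results with one current}\label{sec:proof-one}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
By Theorem~\ref{thm:rank}, $\calF(\sigma_1)-\calF(\sigma_2)$ has infinite rank whenever $\sigma_1\ne\sigma_2$. The two assertions are then parts (iii) and (ii) of Theorem~\ref{thm:abstract}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Fix a nonzero $f\in\LG$. If $\nabla u_{1,f}\cdot\nabla u_{1,g}=0$ in $\Omega$, then the meromorphic function $\partial u_{1,g}/\partial u_{1,f}$ takes only imaginary values, so it is constant. Hence such $g$ form a space of dimension at most one. We can therefore choose $g_1,\dots,g_{2d}\in\LG$ such that the functions $\nabla u_{1,f}\cdot\nabla u_{1,g_i}$ are linearly independent.

The map $\mathbf m(\sigma)=(\langle\Lambda^\Gamma_\sigma f,g_i\rangle)_{i=1}^{2d}$ is analytic on $L^\infty_+(\Omega)$, and its differential at $\sigma=1$ is
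\[
 h\longmapsto\Bigl(-\int_\Omega h\,\nabla u_{1,f}\cdot\nabla u_{1,g_i}\,dx\Bigr)_{i=1}^{2d}.
\]
This differential is onto $\RR^{2d}$. Choose $h_1,\dots,h_{2d}\in L^\infty(\Omega)$ that are mapped to a basis, and choose $h_0\ne0$ in its kernel. By the implicit function theorem, there are conductivities $\sigma_*=1+sh_0+\sum_{i\ge1}y_ih_i$, arbitrarily close to $1$, with $s\ne0$ and $\mathbf m(\sigma_*)=\mathbf m(1)$. For $x,x'$ in a small ball of $\RR^d$, put
\[
 \sigma_x=1+\sum_{i=1}^dx_ih_i,\qquad \sigma'_{x'}=\sigma_*+\sum_{i=1}^dx_i'h_{d+i}.
\]
These conductivities form two disjoint affine discs, because $s\neq0$. Let $\calM$ be their union.

The map $(x,x')\mapsto\mathbf m(\sigma_x)-\mathbf m(\sigma'_{x'})$ vanishes at the origin. Its differential there is invertible if $\sigma_*$ is close enough to $1$. By the implicit function theorem, it still has a zero in the small balls when the pairs $(f,g_i)$ are replaced by any sufficiently close pairs $(\tilde f_i,\tilde g_i)$. A nondegenerate Gaussian measure gives positive mass to every nonempty open set. So such pairs occur with positive probability, whether the currents $\tilde f_i$ are all equal or are drawn independently.
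\end{proof}

\end{document}
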